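\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\DMO}{\DeclareMathOperator}
\DMO{\gr}{gr}\DMO{\qgr}{qgr}\DMO{\coh}{coh}\DMO{\rmod}{mod}\DMO{\ord}{ord}
\DMO{\rk}{rk}\DMO{\End}{End}\DMO{\Hom}{Hom}\DMO{\Ext}{Ext}\DMO{\Tor}{Tor}
\DMO{\GKdim}{GKdim}\DMO{\mult}{mult}\DMO{\Proj}{Proj}
\newcommand{\kk}{\Bbbk}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}\newcommand{\TT}{\mathbb T}
\newcommand{\mc}{\mathcal}\newcommand{\mf}{\mathfrak}
\newcommand{\sO}{\mc O}\newcommand{\sE}{\mc E}\newcommand{\sS}{\mc S}\newcommand{\sX}{\mc X}
\newcommand{\uExt}{\underline{\Ext}}\newcommand{\ee}{\mathbf e}\newcommand{\w}{\mathsf w}
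\newcommand{\bC}{\overline C}\newcommand{\hQ}{\widehat Q}\newcommand{\wt}{\widetilde}

\title{Resolutions of Noncommutative Surface Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a prime complete local algebra over an algebraically closed field. Suppose that $R$ is a maximal order and that its tangent cone is noetherian of GK-dimension two. We show that $R$ has an ideal $I$ of finite codimension such that the Rees ring $T=\bigoplus I^n$ is noetherian and $\qgr T$ is a resolution of singularities of $R$. The exceptional locus consists of smooth curves which cross transversally. No polynomial identity, grading or group action is assumed. This extends the resolution of normal surface singularities to noncommutative rings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The base field $\kk$ is algebraically closed, of any characteristic. Let $(R,\mf m)$ be a prime complete local $\kk$-algebra with residue field $\kk$, and suppose that the tangent cone $\gr_{\mf m}R$ is noetherian of GK-dimension $2$. We call such a ring a \emph{noncommutative surface singularity}; Definition~\ref{def:sing} also allows weighted tangent cones. It is \emph{normal} if it is a maximal order in its Goldie quotient ring. In this paper we prove that every normal noncommutative surface singularity is resolved by blowing up an ideal.

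We first recall the commutative theorem, which goes back to Walker and Zariski in characteristic zero and to Abhyankar in positive characteristic.

\begin{theorem}[\cite{Za,Lip}]\label{ithm:classical}
If $R$ is a commutative normal surface singularity, then $\Proj\bigoplus_n I^n$ is regular for some $\mf m$-primary ideal $I$.
\end{theorem}

For rings finite over their centres one can apply commutative resolution to the centre and the ramification locus. In this way Chan and Ingalls \cite{CI} resolved orders on surfaces, in characteristic prime to the degree. De Deyn \cite{DD} has given a stacky resolution of orders of any dimension in characteristic zero.

Much less is known when the centre is small. Van den Bergh \cite{VdB2} showed how to blow up a point of a \emph{smooth} noncommutative surface, and Chan \cite{Ch} studied noncommutative rational double points. Resolutions have been built for particular families, such as deformations of Kleinian singularities \cite{Bo}. Our starting point is the work of Crawford and Sierra \cite{CS}, who resolve the type $\mathbb A$ quantum Kleinian singularities $\kk_q[u,v]^{C_{n+1}}$ by an explicit toric construction and suggest that other quantum Kleinian singularities can be resolved too. These constructions use the particular form of the ring, and we know of no general existence theorem.

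We adopt the notion of resolution from \cite[Theorem~1.4]{CS}. A noetherian graded ring $T$ with $T_0=R$ gives a category $\sX=\qgr T$, with structure sheaf $\sO=\pi T$, and adjoint functors $\phi^*=\pi(-\otimes_RT)$ and $\phi_*=\Hom_\sX(\sO,-)$. We show:

\begin{theorem}\label{ithm:main}
Let $R$ be a normal noncommutative surface singularity. There is an ideal $I$ of finite codimension in $R$ such that $T=\bigoplus_{n\ge0}I^n$ is noetherian and $\sX=\qgr T$ is a resolution of $\rmod R$, in the following sense.
\begin{enumerate}
\item \emph{(Theorem~\ref{thm:smooth})} $\sX$ has homological dimension at most $2$.
\item \emph{(Proposition~\ref{prop:proper})} $\phi_*\sO=R$, and every $\mathbb R^q\phi_*$ takes $\sX$ to $\rmod R$.
\item \emph{(Proposition~\ref{prop:birational})} $\phi^*$ and $\phi_*$ induce inverse equivalences between $\rmod R$ modulo finite-dimensional modules and $\sX$ modulo objects killed by a power of $I$.
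\end{enumerate}
\end{theorem}

The exceptional locus is a union of smooth curves, each a Cartier divisor, which cross transversally; see Propositions~\ref{prop:noeth} and~\ref{prop:invertible}. The theorem needs no rationality or Gorenstein hypothesis. It applies, for example, to any maximal order $S/fS$, where $S$ is complete local, $\gr S$ is an Artin--Schelter regular algebra of dimension three generated in degree one, and $f$ is a nonzero normal nonunit. Our resolution is in general not minimal.

A Serre quotient of $\sX$ again has homological dimension at most $2$, so we obtain the following. Its affine analogue is false, since $U(\mf{sl}_2)$ has a simple factor of GK-dimension $2$ and infinite global dimension.

\begin{corollary}
A normal noncommutative surface singularity is isolated: the quotient of $\rmod R$ by the finite-dimensional modules has finite homological dimension.
\end{corollary}

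The classical proofs of Theorem~\ref{ithm:classical} use projections to a plane, traces or duality, and we use none of these. We work with filtrations of $R$, whose associated graded rings are noncommutative curves in the sense of Artin and Stafford \cite{AS}. We first find a filtration whose curve is reduced (Theorem~\ref{thm:reduced}). This is an analogue of a theorem of Rees \cite{Re}; compare Ardakov's construction of valuations \cite{Ar}. At a singular point of the curve we then tilt the filtration until a new curve appears, and show that the new curve is less singular.

The tilting step adapts Hironaka's preparation of vertices \cite{Hi}, and resembles semistable reduction \cite{La,AHH} and weighted blowing up \cite{ATW}. A difficulty special to our setting is that a noncommutative curve has many normalisations, so there are many directions in which to tilt. We choose an optimal one, in the spirit of Kempf \cite{Ke}. After finitely many steps only quantum toric singularities remain, of the kind treated in \cite{CS}. These are removed by the Hirzebruch--Jung subdivision.

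\medskip
\noindent{\bf Organisation of the paper.} Section~\ref{PRELIM} collects facts about noncommutative curves. Section~\ref{LIFT} contains the tilting step. It is used in Section~\ref{REDUCED} to make the tangent cone reduced and in Section~\ref{GERM} to improve its singular points. Section~\ref{RING} constructs $T$, and Section~\ref{CAT} completes the proof of Theorem~\ref{ithm:main}.

\section{Preliminaries}\label{PRELIM}

\subsection{Conventions}
Modules are right modules, noetherian means noetherian on both sides, and for graded rings all terms have their graded meaning. Our notation for $\qgr$ follows \cite{AZ}. We write $M\doteq M'$ if two graded spaces agree in large degrees.

A \emph{filtration} $v$ of an algebra $\Lambda$ is given by subspaces $F^n=\{v\ge n\}$ with $1\in F^0$ and $F^nF^{n'}\subseteq F^{n+n'}$. It takes values in a cyclic subgroup of $\QQ$, which we rescale to $\ZZ$ when convenient. Its \emph{Rees ring} $\mc R=\bigoplus_{n\in\ZZ}F^nt^n$ contains the central element $g=t^{-1}$, and $\mc R/(g)=\gr_v\Lambda$. If $\Lambda$ is complete and $\gr_v\Lambda$ is noetherian, then $\mc R$ is noetherian and one-sided ideals of $\Lambda$ are closed \cite[Chapter~II]{LvO}. Homogeneous units, matrix units and central idempotents lift from $\gr_v\Lambda$ to a complete $\Lambda$. We use freely that a noetherian bimodule has the same GK-dimension on both sides \cite{KL}.

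\begin{defn}\label{def:sing}
A filtration $v\ge0$ of $R$ is \emph{admissible} if it is complete and $\gr_vR$ is connected, noetherian of GK-dimension $2$, and has a Veronese subring generated in degree one. A \emph{noncommutative surface singularity} is a prime algebra with an admissible filtration.
\end{defn}

Let $B$ be a noetherian $\mathbb N$-graded ring and $N$ a graded module. Suppose that $\uExt^j_B(B_0,N)$ vanishes in degrees $>\rho$ for all $j\le q$. If $M$ is finitely generated, bounded and concentrated in degrees $\ge l$, then
\begin{equation}\label{eq:bound}
\uExt^q_B(M,N)_{>\rho-l}=0;
\end{equation}
see \cite[Lemma~3.4]{AZ} and \cite[\S6.3]{CS}. We say that $N$ \emph{satisfies $\chi$} if every $\uExt^q_B(B_0,N)$ is right bounded, and that $B$ does if all its finitely generated modules do. The modules $\Tor^B_q(B_0,B/\mf a)$ are bounded. So by \eqref{eq:bound} and change of rings, a $B/\mf a$-module which satisfies $\chi$ over $B/\mf a$ also does so over $B$.

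\subsection{Curves}
An \emph{order} on a reduced curve $Y$ is a coherent torsion-free sheaf of algebras $\sE$ with semisimple generic stalks. We always arrange that $\sO_Y$ is its centre. An invertible $\sE$-bimodule $\mc B$, possibly twisted by an automorphism of $Y$, is \emph{ample} if for every coherent $\mc M$ and $n\gg0$ the sheaf $\mc M\otimes\mc B^{\otimes n}$ is globally generated and has no $H^1$, and likewise on the left.

\begin{theorem}\label{thm:AS}
\begin{enumerate}
\item \emph{(\cite{VdB1}, \cite[Theorems~4.5, 7.4]{AZ})} If $Y$ is projective and $\mc B$ is ample, then $B=\bigoplus_{n\ge0}H^0(\mc B^{\otimes n})$ is noetherian and satisfies $\chi$. The module of twisted sections of a coherent $\sE$-module is finitely generated, and this gives an equivalence $\coh\sE\simeq\qgr B$.
\item \emph{(\cite{AS})} Let $B'$ be a semiprime noetherian connected graded algebra of GK-dimension $2$ which is generated in degree one and has a regular element of degree one. Then $B'\doteq B$ for some $B$ as in \emph{(1)}.
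\end{enumerate}
\end{theorem}

\begin{defn}
A \emph{projective curve} is a semiprime noetherian connected graded algebra $A$ which has a Veronese subring generated in degree one, and has $\GKdim A/P=2$ for all minimal primes $P$. An \emph{affine curve} is a graded algebra $A$ with a homogeneous unit of degree $d>0$ such that the matrix ring $(A_{i-j})_{0\le i,j<d}$ is an order on an affine curve.
\end{defn}

Put $\mc C=\qgr A$ in the projective case, and let $\mc C$ be the category of noetherian graded modules in the affine case. Let $\sO\in\mc C$ be the image of $A$. In both cases $\mc C\simeq\coh\sE$ for an order $\sE$ on a curve $Y$, with $\sE$ corresponding to $\bigoplus_{0\le l<d}\sO(l)$. In the projective case this follows from Theorem~\ref{thm:AS}, applied to $\kk\oplus\bigoplus_{n\ge1}(A_{nd+i-j})_{0\le i,j<d}$ with $d$ sufficiently divisible. We also get that $A$ satisfies $\chi$ and that $A_n=\Hom(\sO,\sO(n))$ for $n\gg0$.

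The points of $Y$ are the blocks of finite length objects of $\mc C$. The shift therefore permutes the points, branches and components of $Y$; \emph{orbits} are orbits for this action. A point is \emph{good} if $Y$ is smooth and $\sE$ is Azumaya there, and \emph{bad} otherwise. The bad points form a finite union of finite orbits. By Tsen's theorem, over the good locus $\mc C$ is the category of coherent sheaves and the $\sO(l)$ are vector bundles.

For each orbit $c$ of components, let $X_c$ be the disjoint union of their smooth projective models. The graded quotient ring of $A$ is a product $Q=\prod_cQ_c$ of graded simple rings, where $(Q_c)_n$ consists of the rational maps $\sO\to\sO(n)$ on $X_c$.

\subsection{Completing at an orbit}
Let $Z\subset Y$ be a finite orbit. The \emph{germ} of $A$ at $Z$ is the noetherian graded ring
\[C=\bigoplus_{n\in\ZZ}\Hom(\widehat\sO_Z,\widehat\sO(n)_Z),\]
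with graded radical $J$. It has no nontrivial central idempotents. The shift permutes the finitely many indecomposable projective $\widehat\sE_Z$-modules, so $C$ has a homogeneous unit $s$ of some degree $d>0$.

If $A$ is affine then $A\to C/J^j$ is onto. If $A$ is projective, there is $\kappa$ such that
\begin{equation}\label{eq:approx}
A_n\to(C/J^j)_n\text{ is onto whenever }j\ge1\text{ and }n\ge\kappa j.
\end{equation}
For $j\le2$ this is ampleness. The general case follows because, after moving powers of $s$ between the factors, $(J^j/J^{j+1})_n$ is spanned by products of $j$ elements of $J$ of degree at least $n/j-d$.

\begin{lemma}\label{lem:complete}
Let $(\Lambda,v)$ have noetherian Rees ring, and suppose that $\gr_v\Lambda=A$ is a curve.
\begin{enumerate}
\item There is a filtered map $\Lambda\to\Lambda_Z$, flat on both sides, with $\gr\Lambda_Z=C$. The Rees ring of $\Lambda_Z$ is complete in each degree with respect to the preimage $\mf J$ of $J$.
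\item Inverting the elements with regular leading form and completing gives a ring $\prod_cD_c$ with $\gr D_c=Q_c$. Let $w_c$ be the filtration of $\Lambda$ induced from $D_c$. Then $v=\min_cw_c$, and the $w_c$-leading form of any $f\in\Lambda$ is regular at the good points of $X_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\Sigma$ be the set of homogeneous elements of $A$ which are units in $C$. A right ideal whose sheaf equals $\sO$ at $Z$ maps onto $C/J$ in large degrees, and so meets $\Sigma$. The same holds on the left. Hence $\Sigma$ is an Ore set, and graded $A\Sigma^{-1}$-modules are modules over the semilocal order $\sE_Z$. In particular the radical of $A\Sigma^{-1}$ has the Artin--Rees property, and the completion is $C$.

As in \cite{Li}, the homogeneous preimage $\wt\Sigma$ of $\Sigma$ is Ore in $\mc R$. Indeed, let $M=\mc R/a\mc R$ with $a\in\wt\Sigma$, and let $m\in M$ be homogeneous. Choose $j$ with $m\mc R\cap g^jM\subseteq mg\mc R$. Since $M/g^jM$ is $\wt\Sigma$-torsion, $ma'=mgr$ for some $a'\in\wt\Sigma$, and then $a'-gr\in\wt\Sigma$ kills $m$.

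Since $g$ is central, the Artin--Rees property lifts to the preimage of the radical in $\mc R\wt\Sigma^{-1}$. Completion at this ideal is therefore exact and flat. Complete, and set $g=1$.

(2) The construction is the same, with central idempotents lifted from $Q$. For the last claim, take $h\in\Lambda$ whose leading form vanishes in $Q_{c'}$ for all $c'\ne c$ and is invertible at given good points of $X_c$. Multiplying $f$ by $h$ increases every $w_{c'}(f)-w_c(f)$. After finitely many such multiplications $w_c(f)=v(f)$, and the leading form then comes from $A$.
\end{proof}

\subsection{Norms}
Let $C$ be a germ, and fix $s$ and $d$. If the graded pieces of $M$ have $d$-periodic dimensions, put $\rk M=\sum_{0\le n<d}\dim M_n$. The graded quotient ring of $C$ is $\hQ=\prod_b\End_{\DD_b}(V_b)$. Here $b$ runs over the orbits of branches of $Y$ at $Z$, which we call the \emph{branches} of $C$, and $\DD_b=\kk((t))[z^{\pm1};\sigma]$ with $\deg z>0$.

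\begin{lemma}
Each $\DD_b$ has a valuation $\ord$, with values $\ZZ$ and graded valuation ring $\Delta_b$, such that $C$ preserves a graded $\Delta_b$-lattice $L_b\subset V_b$. We have $\gr\DD_b=\kk_q[y^{\pm1},x^{\pm1}]$ for some $q\in\kk^\times$, with $\ord y=0$ and $\ord x=1$.
\end{lemma}
\begin{proof}
The ring $(C_{i-j})_{0\le i,j<d}$ acts on $\bigoplus_{0\le l<d}(V_b)_l$ through an order in its full endomorphism ring. So $C$ preserves a graded $\kk[[t]]$-lattice $L$, and every such lattice is within a fixed distance of some $Lt^i$. This applies to $Lz^j$, whose index relative to $L$, summed over $d$ consecutive degrees, is linear in $j$. Hence $Lz^j$ stays within bounded distance of $Lt^{\lceil j\alpha\rceil}$ for some $\alpha\in\QQ$. Give $t$ and $z$ the values $1$ and $\alpha$, rescale, and take $L_b=L\Delta_b$.
\end{proof}

Put $\wt C=\prod_b\End_{\Delta_b}(L_b)$, with radical $\wt J$, and define $\delta(C)=\rk\wt C/C<\infty$.

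A homogeneous basis of the $V_b$ and real \emph{weights} $a_i$ define a function $\ord f=\min(\ord f_{ij}+a_i-a_j)$ on homogeneous elements of $\hQ$. We call it a \emph{norm} if it is non-negative on $C$. After rescaling the basis we may take $0\le a_i<1$, and then $C$ preserves the lattice spanned by the basis. A norm gives a bigraded semisimple ring $\TT=\gr\hQ$ and a subring $\bC=\gr C$. We write $\bC^j$ for the part of order $j$; it equals $\TT^j$ for $j\gg0$.

\begin{lemma}\label{lem:delta}
\begin{enumerate}
\item If $C\subseteq C'\subseteq\hQ$ is a graded ring with $\rk C'/C<\infty$, then $\rk C'/C\le\delta(C)$. Equality holds exactly when $C'$ is a product of endomorphism rings of lattices. The same is true of bigraded rings $\bC\subseteq C'\subseteq\TT$, with the same bound.
\item If $\delta=\delta(C)>0$ and $h=(\delta+\delta^2)^2$, then $\rk\wt C/\wt J\le h$ and $\wt J^h\subseteq C$.
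\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $C'$ preserves the lattices $L_b'=C'L_b$. In a common basis of $L_b$ and $L'_b$, the $(i,j)$ entries of the two endomorphism rings differ by a factor $x^{n_i-n_j}$. These exponents sum to zero, so $C$ has the same corank in both. The bigraded case is identical.

(2) The right annihilator in $C$ of $\wt C/C$ has corank at most $\delta^2$ in $C$, and it is a left ideal $K$ of $\wt C$. The annihilator of $\wt C/K$ is then an ideal of $\wt C$, of corank at most $h$, contained in $C$. It lies in $\wt J$: otherwise it contains the idempotent of a branch, which forces $C=\wt C$.
\end{proof}

\section{Lifting filtrations}\label{LIFT}

In this section $(\Lambda,v)$ is complete, and $C=\gr_v\Lambda$ has a filtration $\ord\ge0$ by graded ideals. We assume the following.
\begin{itemize}
\item The bigraded ring $\bC=\bigoplus\bC^j_n$ is noetherian and finitely generated, with finite-dimensional pieces.
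\item The filtration $\ord$ is cofinal with the powers of $C^{>0}$, and the Rees ring of $\Lambda$ is complete in each degree with respect to the preimage of $C^{>0}$.
\end{itemize}
These hold for the ring $\Lambda_Z$ with a norm having rational weights. They also hold for an admissible filtration of $R$, with $\ord$ given by the powers of the nilradical of $\gr R$.

Choose bihomogeneous generators $x_1,\dots,x_p$ of $\bC$, and a set of words in them forming a basis. A word $\w$ has bidegree $(n(\w),j(\w))$. Given lifts $\xi_i\in\Lambda$ of the $x_i$, each element of $\Lambda$ is uniquely a convergent sum $\sum c_\w\w(\xi)$ over basis words, with $n(\w)$ bounded below. For rational $\lambda>0$ define
\[v_\lambda\Big(\sum c_\w\w(\xi)\Big)=\min\{n(\w)+\lambda j(\w):c_\w\ne0\}.\]
We call $n(\w)+\lambda j(\w)$ the \emph{weight} of $\w$.

Suppose that $v_\lambda$ is a filtration. Then $E=\gr_{v_\lambda}\Lambda$ has an ascending filtration $\deg$, given by $j(\w)$, whose associated graded ring is $\bC$. We write $E_{\le j}$ for its terms, and say that $E$ is \emph{split} if this filtration comes from a second grading of the graded algebra $E$. Also put
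\begin{equation}\label{eq:H}
\Lambda(a,b)=\{v\ge a,\ v_\lambda\ge b\},\qquad\mc H=\bigoplus_{a,b}\Lambda(a,b).
\end{equation}
The two inclusion maps are central elements $u,u'$ of $\mc H$, and $\mc H$ is complete in each bidegree with $\gr_{(u,u')}\mc H=\bC[u,u']$. So $\mc H$ is noetherian, and so is its factor, the Rees ring of $v_\lambda$.

\begin{proposition}\label{prop:lift}
The lifts $\xi$ can be chosen so that one of the following holds.
\begin{enumerate}
\item[(a)] For some $\lambda$, $v_\lambda$ is a filtration and $E$ is not split.
\item[(b)] The closed spans $P_j$ of the $\w(\xi)$ with $j(\w)\ge j$ satisfy $P_iP_j\subseteq P_{i+j}$. In this case every $v_\lambda$ is a filtration with $E$ split, and $\gr_vP_j=C^{\ge j}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U$ be the sum of the $\bC^j$ with $0<j\le\max j(x_i)$. The kernel of $U\otimes_{\bC^0}\bC\to\bC$ is finitely generated. By induction on $j$, it follows that $\bC$ is defined by bihomogeneous relations $f$ with $j(f)$ bounded.

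The basis words $\w$ occurring in $f(\xi)$ have bidegree lexicographically greater than that of $f$. Those with $j(\w)<j(f)$ therefore have $n(\w)>n(f)$. Let $\lambda(\xi)$ be the infimum of
\[\frac{n(\w)-n(f)}{j(f)-j(\w)}\]
over all such pairs $(f,\w)$. These numbers are positive and have bounded denominators, so $\lambda(\xi)$ is infinite or lies in a fixed discrete set.

Let $\lambda\le\lambda(\xi)$. Using the relations, any word in $\xi$ can be written as a combination of basis words of the same bidegree, plus a convergent sum of words of lexicographically greater bidegree and no smaller weight. Modulo an open subspace of $F^n\Lambda$ only finitely many bidegrees survive. So descending induction shows that $v_\lambda$ of any word is at least its weight. Thus $v_\lambda$ is a filtration. If $\lambda(\xi)=\infty$ this holds for all $\lambda$, which gives (b).

Suppose now that $\lambda=\lambda(\xi)$ is finite and $E$ is split. The splitting lifts $x_i$ to an element $x_i+\sum c_\w\w$ of $E$, where the $\w$ have the same weight as $x_i$ and $j(\w)<j(x_i)$. Put $\xi_i'=\xi_i+\sum c_\w\w(\xi)$. The change of basis is unitriangular and preserves $v_\lambda$. Each $v_\lambda(f(\xi'))$ now exceeds the weight of $f$, so $\lambda(\xi')>\lambda$. Moreover $v(\xi_i'-\xi_i)\ge n(x_i)+\epsilon\lambda$, where $\epsilon$ is the least positive value of $\ord$.

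Repeat this step. If we never reach (a) or (b), then $\lambda\to\infty$ and the lifts converge $v$-adically to some $\xi$. Each coefficient of each $f(\xi)$ is eventually constant along the sequence. Hence $\lambda(\xi)=\infty$, and (b) holds.
\end{proof}

\section{A reduced tangent cone}\label{REDUCED}

This section does not use normality. Its goal is:

\begin{theorem}\label{thm:reduced}
Every noncommutative surface singularity $R$ has an admissible filtration such that $\gr R$ is a projective curve.
\end{theorem}

\begin{lemma}\label{lem:pure}
If $v$ is admissible and $G=\gr_vR$, then $\GKdim G/P=2$ for every minimal prime $P$.
\end{lemma}
\begin{proof}
A graded prime factor of $G$ is either a projective curve or has GK-dimension at most $1$ \cite[Theorem~2.5]{KL}. In the latter case it is finite over its centre \cite{SSW}. All these factors satisfy $\chi$, and hence so does $G$.

Call a graded $g$-torsion $\mc R$-module \emph{small} if it has GK-dimension at most $1$. Let $\tau$ be the largest small ideal of $G$, and let $M=\mc R'/\mc R$ be the largest small submodule of $R[t^{\pm1}]/\mc R$. Each element of $M$ is killed by an ideal with small quotient, and such ideals are closed under products. So $\mc R'$ is a ring. It is the Rees ring of a filtration $w\ge v$. The ring $G'=\gr_wR$ has no nonzero small submodule, and $G\to G'$ has kernel $\tau$ and cokernel $M/gM$.

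Modulo torsion, $M$ is the union of the finite length modules $M_j=\ker g^j$, and $M_j/gM_j$ has the same length as $M_1$. So $M/gM$ has finite length modulo torsion. Since $G$ satisfies $\chi$, it follows that $G'$ is a finitely generated $G$-module. Lift its generators to elements $a_i\in R$. By completeness,
\[\{w\ge n\}=\sum a_iF^{n-w(a_i)}+\mf k,\qquad\text{where }\mf k=\{w=\infty\}.\]
The Hilbert--Samuel function of $R/\mf k$ grows quadratically, because $G/\tau\subseteq G'$. That of $R/aR$ does not, for any regular element $a$. As $R$ is prime, $\mf k=0$. Thus $w-v$ is bounded, and so $\tau$ is nilpotent.

Finally, let $U\ne0$ be a noetherian $G$-bimodule with no nonzero small submodule, such as $G/\tau$. A maximal right annihilator prime $P$ of $U$ has $\GKdim G/P=2$. The quotient of $U$ by the annihilator of $P$ embeds in a power of $U$ as a left module, so it has the same property as $U$. By induction a product of such primes kills $G/\tau$, and the lemma follows.
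\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
Suppose that no admissible filtration has a semiprime associated graded ring. Start with any one, and apply Proposition~\ref{prop:lift} to the powers of the nilradical. Case (b) is impossible, as it gives a nonzero nilpotent ideal of $R$. In case (a) the new associated graded ring is a finite module, on both sides, over the reduced quotient of the old one. So the new filtration is admissible.

Iterating, we obtain rings $G_m$, graded by subgroups of $\QQ$, with nilradicals $\mf n_m$. Each $G_{m+1}$ has a non-split ascending filtration whose factors are shifts of the $\mf n_m^j/\mf n_m^{j+1}$. By Lemma~\ref{lem:pure}, $B_m=G_m/\mf n_m$ is a projective curve. Since $B_m=(G_{m+1})_{\le0}$ is semiprime, we get finite extensions $B_m\subseteq B_{m+1}$.

\emph{The chain $B_m$ stabilises.} The multiplicities of finitely generated $B_0$-modules form a discrete set, and $\mult B_m\le\mult G_m=\mult G_0$. After reindexing we may assume that $\mult B_m$ is constant. Then $B_m$ lies in the graded quotient ring of $B_0$, and the bimodule $B_m/B_0$ is supported on finitely many finite orbits. Completing at one of these gives a ring between $C$ and $\hQ$ of finite corank. By Lemma~\ref{lem:delta} the corank is at most $\delta(C)$, which is zero at good points. So the chain stabilises in $\qgr B_0$. As $B_0$ satisfies $\chi$, the chain itself stabilises.

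We may now assume that $B_m=B$ for all $m$. Then $G_{m+1}=B\oplus\mf n_{m+1}$. If $U=\mf n_{m+1}\cap(G_{m+1})_{\le1}$, then $(G_{m+1})_{\le j}=B+U+\dots+U^j$. Hence the maps
\[\rho_j\colon(G_{m+1})_{\le j}\to G_{m+1}/\mf n_{m+1}^{j+1}\]
are onto. If they are all bijective, then $G_{m+1}=\bigoplus U^j$ is split. We show that this happens for large $m$, which is a contradiction.

If $\rho_{j-1}$ is bijective, then $\rho_j$ induces a surjection $\mf n_m^j/\mf n_m^{j+1}\to\mf n_{m+1}^j/\mf n_{m+1}^{j+1}$ of noetherian $B$-modules. By induction on $j$, each $\rho_j$ is bijective for $m\gg0$. Thus, for $m\gg0$ and up to shift, $H_j=\mf n_m^j/\mf n_m^{j+1}$ is independent of $m$, and $\mf n_{m+1}^j$ and $\mf n_m^j$ have finite filtrations with the same factors.

Suppose that $\GKdim\mf n_m^j\le\nu$ for $m\gg0$. The multiplicity of $\mf n_m^j$ in dimension $\nu$ is eventually constant, and it bounds the sum of the multiplicities of the $H_i$ with $i\ge j$. So some $H_i$ has dimension less than $\nu$, and then so has $\mf n_m^i$ for $m\gg0$. Applying this with $\nu=2,1,0$ gives a fixed $j$ with $\mf n_m^j=0$ for $m\gg0$. All the $\rho_j$ are then bijective for large $m$.
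\end{proof}

\section{Improving a germ}\label{GERM}

In this section $\Lambda$ is a completion as in Lemma~\ref{lem:complete}(1), and $C=\gr_v\Lambda$ is its germ.

\subsection{Optimal norms}
The \emph{spectrum} of a norm is the non-decreasing sequence in which each $j$ occurs $\rk\bC^j$ times. We order spectra lexicographically.

\begin{lemma}\label{lem:optimal}
If $\delta(C)>0$, then $C$ has a norm with rational weights whose spectrum is the greatest possible. For a given value of $\delta$, only finitely many sequences occur as such a greatest spectrum.
\end{lemma}
\begin{proof}
Fix a basis spanning a $C$-stable lattice. By Lemma~\ref{lem:delta}(2) it has $r\le h$ elements. The hyperplanes $a_i-a_j-a_{i'}+a_{j'}\in\ZZ$ cut the cube $[0,1]^r$ into finitely many rational cells, and the weights which define norms form a union of closed cells. On an open cell the chain of subspaces $\hQ^{\ge j}$ is constant up to reindexing. So each term of the spectrum is an affine function on the closed cell, and the lexicographic maximum is attained at a vertex.

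The denominators of the vertices are bounded in terms of $h$. Also $\rk\bC^j\le h$ for all $j$, and $\rk\bC^j=\rk\bC^{j+1}$ for $j>h$. Hence, over all bases and all germs with the given $\delta$, the vertices have only finitely many spectra.
\end{proof}

We call such a norm \emph{optimal} and write $o(C)$ for its spectrum.

\subsection{The new curve}
Fix a norm with rational weights, and suppose that $v'=v_\lambda$ is a filtration. Put $E=\gr_{v'}\Lambda$. The unit $s$ gives a unit of degree $d$ in $E_{\le0}=\bC^0$, and we use it to define ranks for $E$ and its germs.

\begin{lemma}\label{lem:annulus}
\begin{enumerate}
\item $E$ is an affine curve.
\item $\Lambda$ embeds in a product $W=\prod_bW_b$ over the branches of $C$. Each $W_b$ is a matrix ring over a ring of series $\sum c_mx^m$, where $m$ runs over a lattice $M_b\subset\QQ^2$ and the support lies in a translate of the positive quadrant. The product $x^mx^{m'}$ is a nonzero multiple of $x^{m+m'}$ plus terms with coordinatewise larger exponents. The filtrations $v,v'$ extend to $W$, and are computed termwise from $(v,v')(x^me_{ij})=m+\mu_i-\mu_j$, for certain $\mu_i\in\QQ^2$.
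\item $\gr_vW=\hQ$, and $\gr_{v'}W$ is the completion of the graded quotient ring of $E$ at its points at infinity. The factors of $\gr_{v'}W$ correspond to the orbits of these points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Filter $\sE=(E_{i-j})_{0\le i,j<d}$ by $\deg$. Its associated graded ring has finite codimension in the corresponding matrix ring for $\TT^{\ge0}$, which is a hereditary order over a polynomial ring in one variable. So $\sE$ is finitely generated and semiprime of GK-dimension $1$, with no nonzero finite-dimensional ideals. By \cite{SSW} it is an order on an affine curve.

(2) The bihomogeneous elements of $\bC$ which are units in $\TT$ form an Ore set, with localisation $\TT$. As in Lemma~\ref{lem:complete}, this set lifts to the ring $\mc H$ of \eqref{eq:H}. Localise, complete at $(u,u')$, and set $u=u'=1$. The resulting ring $W$ has two filtrations, with bigraded ring $\TT$. Now $\TT$ is a product of matrix rings over quantum tori. Lift its central idempotents, its matrix units and the generators of the tori.

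(3) The first claim is clear from (2). Let $\widehat\sE$ be the matrix ring formed from $\gr_{v'}W$ as $\sE$ is formed from $E$. It is a product of matrix rings over $\kk((t))$. Every element of $\TT^j$ with $j\gg0$ is a leading form of an element of $E$. So $\sE$ is unbounded in each factor of $\widehat\sE$, and together with inverses it generates a dense subring. The factors are therefore the completions of the quotient ring of $\sE$ at distinct points at infinity. All such points occur, since $E_{\le j}$ has finite rank.
\end{proof}

\begin{proposition}\label{prop:drop}
Suppose that $\delta(C)>0$, that the norm is optimal, and that $E$ is not split. If $C'$ is a germ of $E$, then either $\delta(C')<\delta(C)$, or $\delta(C')=\delta(C)$ and $o(C')<o(C)$.
\end{proposition}
\begin{proof}
Let $\wt E\supseteq E$ be the ring with completion $\wt C'$ at the orbit of $C'$ which agrees with $E$ elsewhere. Then $\wt E/E\cong\wt C'/C'$. By Lemma~\ref{lem:annulus}(3), $\deg$ extends to $\wt E$, and $\bC\subseteq\gr\wt E\subseteq\TT$. The corank of $\bC$ in $\gr\wt E$ is finite, so $\deg$ is bounded below on $\wt E$, and the corank equals $\delta(C')$. Lemma~\ref{lem:delta} gives $\delta(C')\le\delta(C)$.

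Assume equality, so that $\gr\wt E$ is a product of endomorphism rings of lattices. Let $\ord'$ be an optimal norm of $C'$. We claim that
\begin{equation}\label{eq:ordbound}
\ord'f-\deg f\ \text{ is bounded above on nonzero homogeneous }f\in E.
\end{equation}
Since $\wt E_{<0}$ is nilpotent, the central idempotents of $\gr\wt E$ lift, giving $\wt E=\prod_b\wt E_b$. Suppose that some $\wt E_b$ maps to zero in $\wt C'$. Then its identity lies in $E$, so $\bC$ contains a nontrivial central idempotent. This lifts to $C$, which is impossible. Hence the preimages of the powers of $\wt J'$ form a strictly decreasing chain of ideals in each $\wt E_b$. The bigraded ideals of $\gr\wt E_b$ are the powers of its radical. So the $m$th ideal of the chain has leading forms in the $m$th power of the radical, and \eqref{eq:ordbound} follows.

For a nonzero bihomogeneous $a\in\bC^j$, put
\[\psi(a)=\max\{\ord'f:f\in E_{\le j}\text{ is homogeneous and lifts }a\}-j.\]
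Then $\psi$ is bounded above, $\psi(aa')\ge\psi(a)+\psi(a')$ when $aa'\ne0$, and $\psi\ge0$ on $\bC^0$. If $\psi$ were identically zero, the spaces $E_{\le j}\cap\{\ord'\ge j\}$ would split $E$. Let $j_1$ be least such that $\psi$ is not identically zero on $\bC^{j_1}$.

Suppose first that $\psi\ge0$ on $\bC^{j_1}$. Let $\overline V=\bigoplus_b\gr V_b$, and define
\[\overline V^{\ge c}=\sum_{\psi(a)\ge c}a\overline V.\]
This is a finite flag of bigraded subspaces over the $\gr\DD_b$, and $a\overline V^{\ge c}\subseteq\overline V^{\ge c+\psi(a)}$. Choose a basis adapted to the flag, with levels $c_i$, and lift it to the $V_b$. In this basis our norm has some weights $a_i$. Replace them by $a_i+\epsilon c_i$, for small $\epsilon>0$. An element of $C$ with leading form $a\in\bC^j$ now has order at least $j+\epsilon\psi(a)$, and all orders change by $O(\epsilon)$. So we have a new norm. The terms of the spectrum which are at most $j_1$ do not decrease, and one of them increases. This contradicts optimality.

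Therefore $\psi$ takes a negative value on $\bC^{j_1}$. The values of $\ord'$ on $E_{\le j_1}$, counted with ranks, are the values of $j+\psi$ on the $\bC^j$ with $j\le j_1$. They include all the terms of $o(C)$ below $j_1$, and at least one further value below $j_1$. All of them occur in $o(C')$. Hence $o(C')<o(C)$.
\end{proof}

\subsection{The role of normality}
Call an ideal $P$ of $\Lambda$ \emph{thin} if $\gr_vP$ has finite corank in $C$. Say that $\Lambda$ is \emph{normal} if, for every thin ideal $P$, each endomorphism of $P_\Lambda$ is left multiplication by an element of $\Lambda$.

\begin{lemma}\label{lem:normal}
If $R$ is normal and $\gr R$ is a curve, then each completion $R_Z$ is normal. If $\Lambda$ is normal, then so is the completion of $(\Lambda,v')$ at each finite orbit of $E$.
\end{lemma}
\begin{proof}
Write $S$ for $R$ or $\Lambda$, and $A$ for $\gr R$ or $E$. Let $S'$ be the completion, with germ $C'$. Let $P'\subseteq S'$ be thin, and let $P$ be its preimage in $S$.

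If $S=R$, then $A\to C'/\gr P'$ is onto in large degrees. By completeness, $\gr P$ is the kernel of this map in large degrees.

If $S=\Lambda$, choose $\kappa$ such that $E_{\le\kappa}\to C'/\gr P'$ is onto. The series in basis words with $j(\w)\le\kappa$ form a $v'$-complete space. So any $f\in\Lambda$ is congruent modulo $P$ to such a series $f'$, with $v'(f')$ at least the value of $f$ in $S'/P'$. Again $\gr_{v'}P$ is the kernel of $A\to C'/\gr P'$. If $f=\w(\xi)$ with $j(\w)>\kappa$, then $f-f'$ has the same $v$-leading form as $f$. So $P$ is thin.

In both cases $\gr P$ generates $\gr P'$ on either side, so $P'=PS'=S'P$. Also $\End_S(P)=S$, because $R$ is a maximal order, or because $\Lambda$ is normal. By flatness,
\[\End_{S'}(P')\subseteq\Hom_S(P,S'\otimes_SP)=S'\otimes_S\End_S(P)=S'.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:notb}
If $\Lambda$ is normal and case \emph{(b)} of Proposition~\ref{prop:lift} holds for some norm, then $\delta(C)=0$.
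\end{lemma}
\begin{proof}
Choose an integer $j$ and a unit $\overline\varpi\in\hQ_0$ with $\overline\varpi\hQ^{\ge0}=\hQ^{\ge0}\overline\varpi=\hQ^{\ge j}\subseteq C$. Lift $\overline\varpi$ to $\varpi\in P_j$, which is a regular element. Comparing associated graded ideals gives $\varpi P_j=P_{2j}$. So for $p\in P_j$, the map $f\mapsto\varpi^{-1}pf$ is an endomorphism of $P_j$. By normality $p\in\varpi\Lambda$. Thus $P_j=\varpi\Lambda$, and $C=\hQ^{\ge0}$.

Take the weights in $[0,1)$, and let $\wt C$ be the endomorphism ring of the lattice spanned by the basis. The projections onto the basis vectors of a given weight $a$ now lie in $C$. Lift them to orthogonal idempotents $e_a\in\Lambda$, and for integers $j\ge0$ put
\[\wt P_j=\bigoplus_{a,a'}e_aP_{j+a-a'}e_{a'},\]
where $P_i=\Lambda$ for $i\le0$. Then $\wt P_0=\Lambda$, $\wt P_i\wt P_j\subseteq\wt P_{i+j}$, and $\gr\wt P_j=\wt J^j$ for $j\ge1$. The first paragraph, applied to the $\wt P_j$, gives $C=\wt C$.
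\end{proof}

\begin{theorem}\label{thm:step}
Let $\Lambda$ be normal. There are a norm and a filtration $v'=v_\lambda$ with the following properties. If $\delta(C)>0$, then every germ $C'$ of $E$ has $(\delta(C'),o(C'))<(\delta(C),o(C))$ lexicographically. If $\delta(C)=0$, then $E$ has no bad points.
\end{theorem}
\begin{proof}
For $\delta(C)>0$, take an optimal norm and combine Proposition~\ref{prop:lift}, Lemma~\ref{lem:notb} and Proposition~\ref{prop:drop}.

If $\delta(C)=0$, then $C$ is a matrix ring over $\Delta$, and we take all weights to be zero. Then $\bC$ is a matrix ring over $\kk_q[y^{\pm1},x]$. So $E$ is a matrix ring over a ring $E'$ generated by $y^{\pm1}$ and $x$, in which $xy-qyx$ is a homogeneous element of $\kk[y^{\pm1}]$.

In case (a) of Proposition~\ref{prop:lift} this element is nonzero, so the $v'$-degree of $x$ is an integer multiple of that of $y$. In case (b) we choose $\lambda$ so that the same is true. Some $x'=xy^l$ then has degree zero, and $E'=\kk[x'][y^{\pm1};\sigma]$. All points of this curve are good.
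\end{proof}

\section{A geometric resolution: the ring}\label{RING}

From now on $R$ is a normal noncommutative surface singularity.

\subsection{A tower of filtrations}
Put $\Lambda_0=R$, with a filtration $v_0$ as in Theorem~\ref{thm:reduced}, and let $E_0=\gr R$. Suppose that $(\Lambda_{i-1},v_{i-1})$ has been constructed, with associated graded ring the curve $E_{i-1}$. Let $\Lambda_i$ be the product of its completions at all bad orbits, and let $C_i=\gr_{v_{i-1}}\Lambda_i$. The factors are normal by Lemma~\ref{lem:normal}. Applying Theorem~\ref{thm:step} to each gives a filtration $v_i\ge v_{i-1}$ of $\Lambda_i$, and an affine curve $E_i=\gr_{v_i}\Lambda_i$.

By Lemma~\ref{lem:optimal} the process stops: some $E_m$ has no bad points. Rescale so that all the $v_i$ take integer values. Also multiply $\ord$ on $C_i$ and $\deg$ on $E_i$ by the relevant $\lambda$, so that both equal $v_i-v_{i-1}$ on basis words.

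Pull the $v_i$ back to $R$. For $\alpha\in\ZZ^{m+1}$ put $a_0=\alpha_0$ and $a_i=\alpha_i-\alpha_{i-1}$, and define
\[R_\alpha=\{f\in R:v_i(f)\ge\alpha_i\text{ for all }i\},\qquad S_i(\alpha)=\{f\in(E_i)_{\alpha_i}:\deg f\le a_i,\ \ord f\ge a_{i+1}\}.\]
Here $\ord$ is taken in $C_{i+1}$. The condition on $\deg$ is omitted for $i=0$, and that on $\ord$ for $i=m$. By Lemma~\ref{lem:annulus}(3), these conditions define a coherent sheaf on the projective curve which underlies $E_i$.

Fix a large constant $\kappa$. Call $\alpha$ \emph{steep} if $a_m\ge\kappa$ and $a_i\ge2\kappa a_{i+1}$ for $i<m$. We write $\ee_i$ for the standard basis vectors.

\begin{lemma}\label{lem:level}
If $\alpha$ is steep, the sheaf above has $H^0=S_i(\alpha)$ and $H^1=0$. If $\alpha+\ee_i$ is also steep, then $\dim R_\alpha/R_{\alpha+\ee_i}=\dim S_i(\alpha)$.
\end{lemma}
\begin{proof}
By \eqref{eq:approx}, $(E_0)_n\to(C_1/C_1^{\ge j})_n$ is onto for $n\ge\kappa j$. Similarly $(E_i)_{\le\kappa j}\to C_{i+1}/C_{i+1}^{\ge j}$ is onto for $i\ge1$: the ring $C_{i+1}/J^2$ has finite rank, and we can take products. Without the condition on $\ord$, the sheaf has no $H^1$ once $a_i$ is large. (For $i\ge1$, only $\alpha_i$ modulo the degree of a unit matters.) The first claim follows.

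Write $\Lambda_i(a)=\{v_{i-1}\ge a\}$, and define $\Lambda_i(a,b)$ as in \eqref{eq:H}. We show by induction on $i$ that
\begin{equation}\label{eq:onto}
R_{(\alpha_0,\dots,\alpha_{i-1})}\to\Lambda_i(\alpha_{i-1})/\Lambda_i(\alpha_{i-1},\alpha_{i-1}+2a_i)\quad\text{is onto.}
\end{equation}
The $v_{i-1}$-graded pieces of the target are the $(C_i/C_i^{\ge j})_n$ with $n\ge\alpha_{i-1}$, $j>0$ and $n+j=\alpha_{i-1}+2a_i$. This settles $i=1$. Given \eqref{eq:onto} for $i$, every $f\in(E_i)_n$ with $\deg f\le a_i$ and $\alpha_i\le n<\alpha_i+a_i$ is the $v_i$-leading form of an element of $R_{(\alpha_0,\dots,\alpha_i)}$. By the first paragraph these elements cover the graded pieces needed for $i+1$.

It follows that
\[\dim R/R_\alpha=\dim R/R_{\alpha_0}+\sum_{i\ge1}\dim\Lambda_i(\alpha_{i-1})/\Lambda_i(\alpha_{i-1},\alpha_i).\]
Raising $\alpha_i$ by one adds $\dim\{f\in(E_i)_{\alpha_i}:\deg f\le a_i\}$ and subtracts $\dim(C_{i+1}/C_{i+1}^{\ge a_{i+1}})_{\alpha_i}$. The difference is $\dim S_i(\alpha)$.
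\end{proof}

\subsection{Toric subdivision}
An \emph{old vertex} of \emph{level} $i$ is an orbit $c$ of components of $E_i$. It has a smooth projective curve $X_c$ and, by Lemma~\ref{lem:complete}(2), a filtration $w_c\ge0$ of $R$.

Each branch $b$ of $C_i$ joins an old vertex $c^-$ of level $i-1$ to an old vertex $c^+$ of level $i$. It determines an orbit of \emph{marked points} on each of $X_{c^\pm}$, and all unmarked points are good. The map from $\Lambda_{i-1}$ to the $v_{i-1}$-completion of $W_b$ inverts the elements with regular leading form, so it factors through $D_{c^-}$. Hence $w_{c^-}$ and its leading forms can be computed in $W_b$, using $v_{i-1}$. Likewise $w_{c^+}$ is computed by $v_i$.

Consider the cone of linear forms on $M_b$ spanned by the two coordinates. Subdivide it, using at least one new ray, so that the primitive vectors on adjacent rays form a basis of $M_b^*$. For the primitive vector $\omega$ on each new ray, introduce a \emph{toric vertex} $c$, with the filtration of $W_b$ given by
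\[w_c(x^me_{ij})=\omega(m)+\lfloor\omega(\mu_i)\rfloor-\lfloor\omega(\mu_j)\rfloor.\]
It takes integer values and differs from $\omega(v_{i-1},v_i)$ by less than $1$ on each monomial. So its pullback to $R$ is non-negative. The degree zero part of $\gr_{w_c}W_b$ is a matrix ring over $\kk[t^{\pm1}]$, and we put $X_c=\mathbb P^1$, with $0$ and $\infty$ marked. Each branch now carries a chain of vertices from $c^-$ to $c^+$.

Let $\Pi$ be the set of all vertices. For $\beta\in\ZZ^\Pi$ put
\[R_\beta=\{f\in R:w_c(f)\ge\beta_c\text{ for all }c\in\Pi\}.\]
This is an ideal of finite codimension, and $R_\beta R_{\beta'}\subseteq R_{\beta+\beta'}$. Let $W_b(\beta)$ be the closed span of the monomials which satisfy the inequalities for the chain of $b$.

For a toric vertex $c$ on this chain, put $S_c(\beta)=W_b(\beta)/W_b(\beta+\ee_c)$. For an old vertex $c$, let $S_c(\beta)$ consist of the elements of $(Q_c)_{\beta_c}$ which are regular at the unmarked points and lie in $W_b(\beta)/W_b(\beta+\ee_c)$ at each marked orbit $b$. In both cases $S_c(\beta)=H^0(X_c,\sS_c(\beta))$ for a vector bundle $\sS_c(\beta)$. By Lemma~\ref{lem:complete}(2), taking leading forms gives an injection
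\begin{equation}\label{eq:inj}
R_\beta/R_{\beta+\ee_c}\hookrightarrow S_c(\beta).
\end{equation}

Fix $\alpha^0$ satisfying the steepness inequalities strictly. Extend it to $\theta^0\in\QQ^\Pi$ by giving a toric vertex the value $\omega(\alpha^0_{i-1},\alpha_i^0)$.

\begin{proposition}\label{prop:count}
There is $\epsilon>0$ such that, for $n\gg0$ and all $\beta$ within $\epsilon n$ of $n\theta^0$, the map \eqref{eq:inj} is bijective for all $c$, and $H^1(\sS_c(\beta))=0$ for all old $c$.
\end{proposition}
\begin{proof}
Take $\eta>0$ small, and let $\alpha^\pm$ have entries $\lfloor n(\alpha^0_i\pm\eta)\rfloor$. Extend $\alpha^\pm$ to $\beta^\pm\in\ZZ^\Pi$ by giving a toric vertex the value $\lfloor\omega(\alpha^\pm_{i-1},\alpha^\pm_i)\rfloor-2$. The toric inequalities of $\beta^\pm$ then follow from the old ones. For small $\epsilon$, the box $\beta^-\le\beta\le\beta^+$ contains all the vectors in the statement.

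Let $\beta$ be in the box and let $c$ be old. Then $\sS_c(\beta)$ contains, with finite colength, the $c$-component of one of the sheaves of Lemma~\ref{lem:level}, for a steep vector within $O(\eta n)$ of $n\alpha^0$. So $H^1(\sS_c(\beta))=0$.

Consequently, for any $c\ne c'$, the difference $\dim S_c(\beta)-\dim S_c(\beta+\ee_{c'})$ counts the monomials with $w_c=\beta_c$ and $w_{c'}=\beta_{c'}$ in those $W_b(\beta)$ whose chain contains $c$ and $c'$. This is symmetric in $c$ and $c'$. So there is a function $\Phi$ on the box with
\[\Phi(\beta+\ee_c)-\Phi(\beta)=\dim S_c(\beta).\]
By \eqref{eq:inj}, $\dim R/R_\beta-\Phi(\beta)$ is non-increasing in $\beta$.

Pass from $\beta^-$ to $\beta^+$ by raising the old coordinates, a whole level at a time, and then the toric coordinates. The toric inequalities are redundant throughout, so by Lemma~\ref{lem:level} the function does not change along this path. It is therefore constant on the box, and \eqref{eq:inj} is bijective.
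\end{proof}

\subsection{The ring $T$}
Perturb the toric coordinates of $\theta^0$ slightly, to get $\theta$ such that in the polygon defined by each chain every vertex contributes a side of positive length. For fixed $\gamma$ and $n\gg0$, Proposition~\ref{prop:count} applies to $n\theta+\gamma$, and $\sS_c(n\theta+\gamma)$ involves only the inequalities of $c$ and its neighbours. From now on we define $\sS_c(\beta)$, for all $\beta$, using only these inequalities.

Fix a sufficiently divisible $N$. Let $\mathbb L\subseteq\ZZ^\Pi$ consist of the vectors whose old coordinates are divisible by $N$, and scale $\theta$ so that $\theta\in\mathbb L$. We record three properties of the sheaves $\sS_c$.

First, $\sE_c=\sS_c(0)$ is a hereditary order. It is Azumaya at unmarked points, and at a marked point it is the non-negative part of a matrix ring filtered by weights. If $c'$ is a neighbour of $c$, then $\sS_c(\ee_{c'})$ is its radical at the points where they meet.

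Second, for $\nu\in\mathbb L$ we have
\begin{equation}\label{eq:mult}
\sS_c(\beta)\sS_c(\nu)=\sS_c(\beta+\nu)=\sS_c(\nu)\sS_c(\beta).
\end{equation}
At unmarked points this holds because $\sO(\nu_c)$ is locally isomorphic to $\sO$. At the marked points between $c$ and $c'$, the two primitive vectors form a basis. So some unit $x^m$ has $(w_c,w_{c'})=(\nu_c,\nu_{c'})$, and it generates $\sS_c(\nu)$ on both sides.

Third, the invertible bimodule $\sS_c(\theta)$ is ample. If $X_c$ has no marked points, then $c$ has level $0$ and this follows from Theorem~\ref{thm:AS}. Otherwise the divisor $Z$ of marked points is ample and shift-invariant, so it is enough that $H^1(\sS_c(n\theta)(-jZ))=0$ for fixed $j$ and $n\gg0$. For old $c$ this is Proposition~\ref{prop:count}. For toric $c$ it holds because the side has positive length.

Now define
\[T(\gamma)=\bigoplus_{n\ge0}R_{n\theta+\gamma},\qquad T=T(0),\qquad\mf a_c=T(\ee_c),\qquad B_c=\bigoplus_{n\ge0}S_c(n\theta).\]
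By Proposition~\ref{prop:count},
\begin{equation}\label{eq:layers}
T(\gamma)/T(\gamma+\ee_c)\doteq\bigoplus_nS_c(n\theta+\gamma).
\end{equation}

\begin{proposition}\label{prop:noeth}
After replacing $\theta$ by a multiple, $T=\bigoplus I^n$ for an ideal $I$ of finite codimension, and both $T$ and the Rees ring $\wt T=\bigoplus_{n\in\ZZ}R_{n\theta}$ are noetherian. Each $T/\mf a_c$ satisfies $\chi$, and $\qgr T/\mf a_c\simeq\coh\sE_c$ is hereditary. For $c\ne c'$ the category $\qgr T/(\mf a_c+\mf a_{c'})$ is semisimple.
\end{proposition}
\begin{proof}
We have $T/\mf a_c\doteq B_c$, so the last two statements follow from Theorem~\ref{thm:AS}(1) and the properties above. The associated graded ring of the filtration $R_{n\theta}$ is $T/T(\theta)$. It has a finite filtration with factors as in \eqref{eq:layers}, and these are noetherian on both sides. The filtration is equivalent to $v_0$ and hence complete. So $\wt T$ is noetherian, and so is its non-negative part $T$.

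Choose $l$ such that each $\sS_c(l\theta)$ is globally generated on the left. Then $B_c(B_c)_l\doteq B_c$, so every finitely generated right $B_c$-module has $M_n(B_c)_l=M_{n+l}$ for $n\gg0$. Apply this to the factors above. By completeness, $R_{n\theta}R_{l\theta}=R_{(n+l)\theta}$ for $n\gg0$. Replace $\theta$ by a large multiple of $l\theta$, and put $I=R_\theta$.
\end{proof}

\begin{proposition}\label{prop:invertible}
Each $\mf a_c$ is invertible in $\qgr T$: there is a bimodule $\mf b_c\subseteq R[t]$, finitely generated on both sides, with $\mf a_c\mf b_c\doteq T\doteq\mf b_c\mf a_c$.
\end{proposition}
\begin{proof}
All the $T(\gamma)$ are finitely generated on both sides. We first show that, for $\nu\in\mathbb L$,
\begin{equation}\label{eq:prod}
T(\gamma)T(\nu)\doteq T(\gamma+\nu)\doteq T(\nu)T(\gamma).
\end{equation}
A submodule of \eqref{eq:layers} which generates the corresponding sheaf is everything in large degrees. So by \eqref{eq:mult}, $T(\gamma)T(\nu)$ covers $T(\beta+\nu)/T(\beta+\nu+\ee_c)$ in large degrees for every $\beta\ge\gamma$. Hence the quotient $M=T(\gamma+\nu)/T(\gamma)T(\nu)$ has $M_n=M_nI$ for $n\gg0$, and Nakayama's lemma applies. The other equality is symmetric. For toric $c$ we have $\ee_c\in\mathbb L$, and we take $\mf b_c=T(-\ee_c)$.

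Let $c$ be old. Fix a component of $X_c$. The set of $l$ for which $\sO(l)$ is nonzero on it is periodic modulo $N$; let $p$ be the number of these in one period. The ring $D_c$ is the endomorphism ring of a filtered vector space over a valued division ring, and up to translation and sign these $l$ are the jumps of the filtration. An element of $\mf a_c$ moves each step into the next, up to a shift by a multiple of $N$. Hence $\mf a_c^p\subseteq T(N\ee_c)$.

At a marked orbit the neighbour $c'$ is toric. Changing the matrix units by monomials, we can arrange that $w_{c'}(e_{ij})=0$. The part of $\gr_{w_c}W_b$ with $w_{c'}\ge0$ is then a matrix ring over $\kk[[t]][z^{\pm1};\sigma]$, just as at a good orbit. So the $\sO(l)$ extend to vector bundles on $X_c$, with $\sS_c(j\ee_c)=\mc Hom(\sO,\sO(j))$. Composing through the successive nonzero $\sO(l)$ shows that
\[\sS_c(N\ee_c)=\sum\sS_c(j_1\ee_c)\cdots\sS_c(j_p\ee_c),\]
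where the sum is over positive $j_i$ with total $N$. By \eqref{eq:layers} and \eqref{eq:prod},
\[T(N\ee_c)\doteq\mf a_c^p+T((N+1)\ee_c)\doteq\mf a_c^p+T(N\ee_c)\mf a_c.\]
Iterating $p$ times gives $T(N\ee_c)\doteq\mf a_c^p$. Take $\mf b_c=T(-N\ee_c)\mf a_c^{p-1}$.
\end{proof}

\section{A geometric resolution: the category}\label{CAT}

Let $\sX=\qgr T$, and let $g\in\wt T_{-1}$ be the usual central element. Since $\wt T/T$ is right bounded, we have $M\otimes_T\wt T\doteq M$ for every finitely generated $M$. So each object of $\sX$ is $\pi N$ for a finitely generated graded $\wt T$-module $N$. The ideal $IT=T(\theta)$ contains a product of the $\mf a_c$. So each $N/g^jN$ has a finite filtration whose factors are modules over the rings $T/\mf a_c$.

\begin{lemma}\label{lem:formal}
The module $N$ satisfies $\chi$ over $T$. For all $\mc M\in\sX$ and all $q$,
\[\Ext^q_\sX(\mc M,\pi N)=\varprojlim_j\Ext^q_\sX(\mc M,\pi(N/g^jN)).\]
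\end{lemma}
\begin{proof}
By Proposition~\ref{prop:noeth}, each $g^jN/g^{j+1}N$ satisfies $\chi$. For large $j$ these are shifts of a single module towards lower degrees. So for each $q$, the modules $\uExt^q_T(R,N/g^jN)$ have a right bound independent of $j$.

Each $N_n$ is the inverse limit of the finite-dimensional spaces $(N/g^jN)_n$. Using a resolution by finitely generated free modules, we get
\[\uExt^q_T(M,N)_n=\varprojlim_j\uExt^q_T(M,N/g^jN)_n\]
for every finitely generated $M$. Taking $M=R$ shows that $N$ has the same bounds. Now write $\mc M=\pi M$. By \eqref{eq:bound}, a single truncation $M_{\ge l}$ computes $\Ext^q_\sX(\mc M,-)$ for $N$ and for all the $N/g^jN$. The formula follows.
\end{proof}

\begin{theorem}\label{thm:smooth}
$\Ext^q_\sX(\mc M,\mc N)=0$ for all $\mc M,\mc N\in\sX$ and all $q\ge3$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:formal} we may assume that $\mc N=\pi N$ for a module $N$ over $B=T/\mf a_c$. Write $\mc M=\pi M$, and truncate $\mf b_c$ so that $\mf a_c\mf b_c\subseteq T$. An element of $T$ of large degree has the form $\sum b_ia_i$ with $b_i\in\mf b_c$ and $a_i\in\mf a_c$. Right multiplication by it on the left module $\mf a_c$ factors through a free module. Hence $\Tor^T_q(M,B)=\Tor^T_{q-1}(M,\mf a_c)$ is torsion for $q\ge2$.

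The module $\Tor^T_q(M_{\ge l},B)$ lies in degrees $\ge l$ and agrees with $\Tor^T_q(M,B)$ in large degrees. So the limit over $l$ of the change of rings spectral sequences is
\begin{equation}\label{eq:ss}
\Ext^p_{\qgr B}(\pi\Tor^T_q(M,B),\pi N)\Rightarrow\Ext^{p+q}_\sX(\mc M,\mc N).
\end{equation}
Since $\qgr B$ is hereditary, only the terms with $p,q\le1$ can be nonzero.
\end{proof}

\begin{proposition}\label{prop:proper}
We have $\phi_*\sO=R$. For $\mc N\in\sX$, each $\mathbb R^q\phi_*\mc N=\Ext^q_\sX(\sO,\mc N)$ is a finitely generated $R$-module, and is finite-dimensional if $q\ge1$.
\end{proposition}
\begin{proof}
An endomorphism of $\sO$ is left multiplication by an element of the quotient ring of $R$ which preserves some $I^l$. As $R$ is a maximal order, this element lies in $R$.

Write $\mc N=\pi N$. Since $N$ satisfies $\chi$, for $n\gg0$ we have $\phi_*\mc N(n)=N_n$ and $\mathbb R^q\phi_*\mc N(n)=0$ for $q\ge1$. The kernel and cokernel of $g^n\colon\mc N(n)\to\mc N$ are killed by a power of $g$. By \eqref{eq:ss}, their cohomology is built from that of coherent sheaves on the projective curves $X_c$, and so is finite-dimensional. The result follows from the long exact sequences.
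\end{proof}

\begin{proposition}\label{prop:birational}
The functors $\phi^*$ and $\phi_*$ induce inverse equivalences between $\rmod R$ modulo finite-dimensional modules and $\sX$ modulo objects killed by a power of $I$.
\end{proposition}
\begin{proof}
The exact functor $N\mapsto N/(g-1)N$ identifies $\rmod R$ with the category of finitely generated graded $\wt T$-modules modulo $g$-torsion. Its quasi-inverse is $M\mapsto M\otimes_R\wt T$. A finitely generated $\wt T$-module is $g$-torsion exactly when it is killed by a power of $I$ and has left bounded grading. A module without $g$-torsion is right bounded exactly when $N/(g-1)N$ is finite-dimensional. So we obtain an equivalence of the two quotient categories, with quasi-inverse induced by $\phi^*$.

For $n\gg0$, the two maps from $N_n$ to $\phi_*\pi N$ and to $N/(g-1)N$ have finite-dimensional kernels and cokernels. For the first this was shown in the proof of Proposition~\ref{prop:proper}. The second is a composite of finitely many multiplications by $g$, each with finite-dimensional kernel and cokernel. Hence the equivalence is induced by $\phi_*$.
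\end{proof}

Together with Proposition~\ref{prop:noeth}, the last three results prove Theorem~\ref{ithm:main}.

\end{document}
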